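# Tensorization of the Sobolev-to-Lipschitz property, the Rademacher property and metric Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Sobolev-to-Lipschitz property tensorizes for all quasi-regular strongly local Dirichlet spaces and all extended pseudo-distances. The Rademacher property tensorizes for all Borel extended pseudo-distances, without a carré du champ. Both results extend to countable products. The method is nonlinear, and it also solves the tensorization problem for Sobolev spaces: $W^{1,p}(X\times Y)=J^{1,p}(X,Y)$ isometrically, for all metric measure spaces and all $1\le p<\infty$.

## 1. Results

### 1.1 Dirichlet spaces

As in [DS1, DS2], a *Dirichlet space* is a quasi-regular strongly local Dirichlet form $(\mathcal E,\mathcal F)$ on $L^2(X,m)$. Here $X$ is a Luzin space and $m$ is a $\sigma$-finite Borel measure with full support. A $\sigma$-algebra $\Sigma$ between the Borel $\sigma$-algebra and its completion is fixed.

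Let $\Gamma(f)$ be the energy measure of a function $f$ in the broad local domain $\mathcal F^\bullet_{\rm loc}$, and put
$$\mathbb L=\{f\in\mathcal F^\bullet_{\rm loc}\cap L^\infty(m):\Gamma(f)\le m\}.$$
For an extended pseudo-distance $d:X\times X\to[0,\infty]$, consider the following properties.

- **(Rad)** Every bounded $\Sigma$-measurable 1-Lipschitz function belongs to $\mathbb L$.
- **(SL)** Every $f\in\mathbb L$ has a $\Sigma$-measurable 1-Lipschitz representative.
- **(cSL)** Every continuous $f\in\mathbb L$ is 1-Lipschitz.

The restriction to bounded functions is immaterial [DS2]. The *intrinsic distance* is $\sup\{f(x)-f(x'):f\in\mathbb L\text{ continuous}\}$.

To our knowledge, the best general tensorization results are those of Dello Schiavo and Suzuki [DS2]. They assume that each factor is a complete separable metric space, with its metric topology and a measure finite on bounded sets. They prove:

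- (Rad) passes to the product if both forms admit a carré du champ (Theorem 5.9).
- (SL) on the factors gives (cSL) on the product (Theorem 5.10). They obtain (SL) on the product for quadratic Cheeger energies under doubling and Poincaré assumptions (Corollary 5.19).
- The intrinsic distance tensorizes if both factors satisfy (Rad) and (SL) (Corollary 5.16).

**Theorem A.** *Let $X,Y$ be Dirichlet spaces with extended pseudo-distances $d_X,d_Y$. Give $X\times Y$ the product form, the product $\sigma$-algebra and $d=(d_X^2+d_Y^2)^{1/2}$.*

(a) *The product satisfies* (SL) *if and only if both factors do.*

(b) *If $d_X,d_Y$ are Borel, the product satisfies* (Rad) *if and only if both factors do.*

(c) *If $d_X,d_Y$ are continuous, the product satisfies* (cSL) *if and only if both factors do.*

(d) *If $d_X,d_Y$ are the intrinsic distances and are continuous, then $d$ is the intrinsic distance of the product.*

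(e) *Parts* (a) *and* (b) *hold for countable products, with $d=(\sum_i d_i^2)^{1/2}$, when each $m_i$ is a probability measure and $1\in\mathcal F_i$.*

Thus, in the setting of those theorems of [DS2], each of the three properties tensorizes on its own. Parts (a), (b) and (e) also cover non-separable distances, such as those of Wiener and configuration spaces. There, balls are typically null and Lipschitz functions need not be continuous.

### 1.2 Metric measure spaces

A *metric measure space* is a complete separable metric space with a nonzero Borel measure that is finite on bounded sets. Let $W^{1,p}$ be the space of a.e.-classes of Newtonian functions, and $|Df|$ the minimal $p$-weak upper gradient [HKST].

Write $F_x=F(x,\cdot)$ and $F^y=F(\cdot,y)$. The Beppo Levi space $J^{1,p}(X,Y)$ consists of the $F\in L^p(X\times Y)$ whose sections are almost all in $W^{1,p}$, and for which
$$|D_XF|(x,y)=|DF^y|(x),\qquad |D_YF|(x,y)=|DF_x|(y)$$
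lie in $L^p(X\times Y)$. The *tensorization problem*, going back to [AGS2], asks whether $J^{1,p}(X,Y)=W^{1,p}(X\times Y)$ isometrically. Positive answers were known in these cases:

- $p=2$, for RCD spaces [AGS2], for two doubling spaces with a Poincaré inequality [APS], and when one factor is an interval [GH];
- one factor doubling with a Poincaré inequality, in the settings of [ERS1, GGN];
- $p=2$, with both factors infinitesimally quasi-Hilbertian [ERS2].

For general spaces and $p>1$, [ERS2] proves the inequality "$\ge$" in (1.1) below, and equality on the algebraic tensor product.

Throughout, $N$ is a norm on $\mathbb R^2$ with $N(a,b)=N(|a|,|b|)$ and $N(1,0)=N(0,1)=1$. Its dual norm $N^*$ has the same properties, and both are monotone on $[0,\infty)^2$. They are set to $\infty$ when an argument is infinite.

**Theorem B.** *Let $X,Y$ be arbitrary metric measure spaces and $1\le p<\infty$. Give $X\times Y$ the product measure and the distance $N(d_X,d_Y)$.*

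(a) *$W^{1,p}(X\times Y)=J^{1,p}(X,Y)$, and every $F$ in this space satisfies*
$$|DF|=N^*(|D_XF|,|D_YF|)\quad\text{a.e.}\tag{1.1}$$

(b) *For every such $F$ there are $F_n$ in the algebraic tensor product $W^{1,p}(X)\otimes W^{1,p}(Y)$ with $F_n\to F$ and $|DF_n|\to|DF|$ in $L^p$.*

(c) *Suppose that on both factors every $f\in W^{1,p}$ with $|Df|\le1$ has a 1-Lipschitz representative. Then the same holds on $X\times Y$.*

In particular, the Cheeger energy always tensorizes. Part (b) is density in energy; we do not address the question of norm density raised in [ERS2].

### 1.3 Method

The proof of [DS2, Theorem 5.10] uses the linear heat semigroup, and [ERS2] uses the theory of bilinear Dirichlet forms. We instead regularize in $x$ by a nonlinear *order-preserving* map. Order preservation keeps the regularity in $y$ intact.

Several ingredients are borrowed. Our axioms are close to Weaver's [We]. Lemma 3.1 is the lattice Stone–Weierstrass argument, and Lemma 3.2 is standard for nonlinear Dirichlet forms [CG]. Lemma 4.2 is akin to Arveson's results on products of preordered measure spaces [Ar]. Lemma 4.4 is a discrete form of the duality between Hamilton–Jacobi and continuity inequalities (compare [AES]). The criterion (5.3) is in the spirit of [HR], and the rounding in Section 6 is that of the Lovász extension.

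## 2. Gradients and their products

In Sections 2, 3, 4 and 6, $(X,\mu)$ and $(Y,\nu)$ are standard Borel probability spaces. *Bounded convergence* means a.e. convergence of a uniformly bounded sequence. We write $(f\oplus g)(x,y)=f(x)+g(y)$.

**Definition 2.1.** Let $1\le p\le\infty$. A *$p$-gradient* on $X$ is a linear subspace $S\subset L^\infty(\mu)$ together with a map $f\mapsto|Df|$ from $S$ to $L^p_+(\mu)$ such that:

- **(G1)** If $f=(f_1,\dots,f_k)\in S^k$ and $\Phi\in C^1(\mathbb R^k)$, then $\Phi(f)\in S$ and $|D\Phi(f)|\le\sum_i|\partial_i\Phi(f)|\,|Df_i|$.
- **(G2)** If $f_n\in S$, $f_n\to f$ boundedly and $|Df_n|\le g\in L^p$ for all $n$, then $f\in S$ and $|Df|\le g$.

Its *unit ball* is $\mathbb L=\{f\in S:|Df|\le1\}$.

By (G1), $|D\cdot|$ is a pointwise seminorm vanishing on constants. Applying (G2) to tails improves its conclusion to
$$|Df|\le\limsup_n|Df_n|.\tag{2.1}$$
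Approximating $f$ by $f-n^{-1}\arctan(nf)$ shows that $|Df|=0$ a.e. on $\{f=0\}$. This gives *locality*: $|Df|=|Dg|$ a.e. on $\{f=g\}$. Approximating $|f|$ by $(f^2+1/n)^{1/2}$ shows that $S$ is a lattice. Hence $\mathbb L$ is a lattice, closed under bounded convergence.

Put $r=p$ if $p<\infty$, and $r=1$ if $p=\infty$. Let
$$K_M=\{(f,g)\in L^1\times L^r: f\in S,\ |f|\le M,\ |Df|\le g\},$$
with the additional condition $g\le M$ if $p=\infty$. This set is convex. It is closed by (2.1), since an $L^r$-convergent sequence has a dominated a.e. convergent subsequence. Hence it is weakly closed.

**Lemma 2.2.** *Let $Y$ carry a $p$-gradient. Suppose $F\in L^\infty(\mu\otimes\nu)$, $g\in L^p(\mu\otimes\nu)$, and for a.e. $x$ we have $F_x\in S_Y$ and $|DF_x|\le g_x$.*

(a) *There is $|D_YF|\in L^p(\mu\otimes\nu)$ with $|D_YF|_x=|DF_x|$ for a.e. $x$.*

(b) *Let $\rho$ be a probability density on $X$, bounded if $p<\infty$, and write $\langle F,\rho\rangle=\int F_x\,\rho(x)\,d\mu(x)$. Then $\langle F,\rho\rangle\in S_Y$ and $|D\langle F,\rho\rangle|\le\langle|D_YF|,\rho\rangle$.*

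*Proof.* (a) For $\phi\in L^\infty_+(\nu)$, the function $(f,h)\mapsto\int\phi|Df|\,d\nu$ is lower semicontinuous on $K_M$. Indeed, if $(f_n,h_n)\to(f,h)$, every subsequence has a further subsequence along which $|Df_n|$ is dominated and converges weakly in $L^r$ to some $h'$. Then $(f,h')\in K_M$, so $|Df|\le h'$.

Compose this function with the measurable map $x\mapsto(F_x,g_x)\in K_M$, for $M$ large. We find that $x\mapsto|DF_x|\in L^1(\nu)$ is weakly measurable. By Pettis' theorem it belongs to $L^1(\mu;L^1(\nu))=L^1(\mu\otimes\nu)$.

(b) The barycentre of the $K_M$-valued map $x\mapsto(F_x,|DF_x|)$ lies in the closed convex set $K_M$. ∎

Now let both spaces carry $p$-gradients. Let $J$ be the space of functions satisfying the hypothesis of Lemma 2.2 in both variables, and put
$$|\nabla F|=N^*(|D_XF|,|D_YF|).$$

**Lemma 2.3.** *$(J,|\nabla\cdot|)$ is a $p$-gradient on $X\times Y$.*

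*Proof.* (G1) follows from (G1) on sections, because $N^*$ is monotone and sublinear.

Let $F_n\to F$ boundedly with $|\nabla F_n|\le g\in L^p$. The pairs $(|D_XF_n|,|D_YF_n|)$ are dominated by $g$. By weak compactness and Mazur's lemma, convex combinations of their tails converge a.e. to some $(g_1,g_2)$, and $N^*(g_1,g_2)\le g$. The same combinations of the $F_n$ converge boundedly to $F$. By (2.1) on sections, $F\in J$, $|D_XF|\le g_1$ and $|D_YF|\le g_2$. ∎

## 3. Two tools

For a nonempty countable family $\mathcal A$ of bounded Borel functions, put $d_{\mathcal A}(x,x')=\sup_{\phi\in\mathcal A}|\phi(x)-\phi(x')|$.

**Lemma 3.1.** *Let $f\in L^\infty(\mu)$ be 1-Lipschitz for $d_{\mathcal A}$ on a conull set. Then $f$ is a bounded limit of elements of the lattice generated by the constants and the functions $\pm\phi+c$, with $\phi\in\mathcal A$ and $c\in\mathbb R$.*

*Proof.* Fix a compatible Polish topology and $\varepsilon>0$. By Lusin's theorem, the conull set contains a compact set $K$ with $\mu(K)>1-\varepsilon$ on which $f$ and all $\phi\in\mathcal A$ are continuous.

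For $x,x'\in K$ there is $\ell=\pm\phi+c$ with $\ell(x)=f(x)$ and $\ell(x')>f(x')-\varepsilon$. By compactness, a finite maximum $\ell_x$ of such functions satisfies $\ell_x(x)=f(x)$ and $\ell_x>f-\varepsilon$ on $K$. By compactness again, a finite minimum of the $\ell_x$ is within $\varepsilon$ of $f$ on $K$. Truncate at $\pm\|f\|_\infty$ and take $\varepsilon=2^{-n}$. ∎

**Lemma 3.2.** *Let $E:L^2(\mu)\to[0,\infty]$ be convex and lower semicontinuous. Suppose that $E(0)=0$, that $E(u+c)=E(u)$ for constants $c$, and that*
$$E(u\wedge v)+E(u\vee v)\le E(u)+E(v).$$
*Let $Tu$ be the minimizer of $w\mapsto E(w)+\|w-u\|_2^2$. Then $T$ is 1-Lipschitz on $L^2$ and order preserving, and*
$$T(u+c)=Tu+c,\qquad\int Tu\,d\mu=\int u\,d\mu,\qquad\|Tu\|_\infty\le\|u\|_\infty.$$

*Proof.* Proximal maps are well defined and 1-Lipschitz. Let $u\le v$, $a=Tu$ and $b=Tv$. Pointwise,
$$|a\wedge b-u|^2+|a\vee b-v|^2\le|a-u|^2+|b-v|^2.$$
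So $(a\wedge b,a\vee b)$ is also a pair of minimizers, and uniqueness gives $a\le b$. The first identity is clear. The second follows by comparing $Tu$ with $Tu+c$. The bound follows from order preservation and $Tc=c$. ∎

## 4. The unit ball of a product

In this section $p=\infty$, and $\mathbb L_{X\times Y}$ is the unit ball of $(J,|\nabla\cdot|)$.

Choose a countable $L^1$-dense set $\mathcal A_X\subset\mathbb L_X$, with bounded Borel representatives, and put $\bar d_X=d_{\mathcal A_X}$. Every $f\in\mathbb L_X$ is an a.e. limit of elements of $\mathcal A_X$, so it is 1-Lipschitz for $\bar d_X$ on a conull set. Define $\mathcal A_Y$ and $\bar d_Y$ likewise.

**Theorem 4.1.** *For $F\in L^\infty(\mu\otimes\nu)$ the following are equivalent.*

1. *$F\in\mathbb L_{X\times Y}$.*
2. *$F$ is 1-Lipschitz for $N(\bar d_X,\bar d_Y)$ on a conull set.*
3. *$F$ is a bounded limit of elements of the lattice generated by the functions $(\alpha f\oplus\beta g)+c$, where $f\in\mathbb L_X$, $g\in\mathbb L_Y$, $c\in\mathbb R$ and $N^*(\alpha,\beta)\le1$.*

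For functions on $X$, write $u\preceq_a w$ if there is a conull set $X_0$ such that
$$u(x)\le w(x')\quad\text{for all }x,x'\in X_0\text{ with }\bar d_X(x,x')<a.$$
We use the same notation on $Y$. The relation is preserved by countable suprema, and $u\preceq_aw$ is equivalent to $-w\preceq_a-u$. The pairs $(u,w)\in L^2\times L^2$ with $u\preceq_aw$ form a closed convex sublattice. It contains $(0,0)$ and is invariant under adding $(c,c)$.

The first lemma composes inequalities that hold only on almost every section. This requires proof, since the intermediate point $(x',y)$ may lie in an exceptional set.

**Lemma 4.2.** *Let $F_{ij}\in L^\infty(\mu\otimes\nu)$, $i,j\in\{0,1\}$, satisfy*
$$(F_{0j})^y\preceq_a(F_{1j})^y\ \text{ for a.e. }y,\qquad (F_{i0})_x\preceq_b(F_{i1})_x\ \text{ for a.e. }x.$$
*Then there is a conull set $\Omega$ such that $F_{00}(x,y)\le F_{11}(x',y')$ whenever $(x,y),(x',y')\in\Omega$, $\bar d_X(x,x')<a$ and $\bar d_Y(y,y')<b$.*

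*Proof.* Regard pairs of functions on $X$ as functions on $\hat X=X\times\{0,1\}$, with its natural probability measure. Let $T$ be the metric projection of $L^2(\hat X)$ onto $\{(u,w):u\preceq_aw\}$. It is order preserving, by Lemma 3.2 applied to the convex indicator of this set. For a.e. $y$ it fixes $\hat F_j(y)=((F_{0j})^y,(F_{1j})^y)$.

Take $\varepsilon>0$ and a finite partition of $\hat X$ into sets $A$ of positive measure. Let $v_A^j(y)$ be the mean of $\hat F_j(y)$ over $A$. Taking barycentres in the second hypothesis gives $v_A^0\preceq_bv_A^1$. Put
$$u_j(y)=\sum_A\varepsilon\lfloor v^j_A(y)/\varepsilon\rfloor\,1_A\in L^2(\hat X).$$
These maps take finitely many values. There is a conull set $Y_0$ such that $u_0(y)\le u_1(y')$ for $y,y'\in Y_0$ with $\bar d_Y(y,y')<b$.

Choose Borel representatives of the images under $T$ of these finitely many values, and set $F'_{ij}(x,y)=(Tu_j(y))(x,i)$. Only finitely many a.e. relations on $X$ are involved. Hence there is a single conull set $X_0$ such that
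$$F'_{00}(x,y)\le F'_{10}(x',y)\le F'_{11}(x',y')$$
whenever $x,x'\in X_0$, $y,y'\in Y_0$, $\bar d_X(x,x')<a$ and $\bar d_Y(y,y')<b$. The first inequality comes from the range of $T$, and the second from order preservation.

Let $\varepsilon\to0$ along a refining, generating sequence of partitions. Since $T$ is 1-Lipschitz and fixes $\hat F_j(y)$, we have $F'_{ij}\to F_{ij}$ in $L^2$. Pass to an a.e. convergent subsequence. ∎

**Lemma 4.3.** *Let $\delta,\sigma,\eta>0$ and $\lambda=\eta/(\eta+\sigma)$. If $w_0,\dots,w_n\in S_X$ satisfy*
$$\delta|Dw_k|\le w_k-w_{k-1}\le\sigma\qquad(1\le k\le n),$$
*then $w_0\preceq_{\lambda n\delta}w_n+\eta$.*

*Proof.* For $q\in\mathbb Q$ let $\tau_q=\delta\sum_{k=1}^n\min\{1,(w_k-q)^+/\eta\}$. By locality,
$$|D\tau_q|\le\frac1\eta\sum_{k=1}^n1_{\{q<w_k<q+\eta\}}(w_k-w_{k-1})\le\frac{\eta+\sigma}\eta.$$
The last inequality holds because the intervals $[w_{k-1},w_k]$ that occur do not overlap and lie in $[q-\sigma,q+\eta]$. So $\lambda\tau_q\in\mathbb L_X$.

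Work on a conull set on which all $\lambda\tau_q$ are 1-Lipschitz and $w_0\le\dots\le w_n$. If $w_0(x)>w_n(x')+\eta$, choose $q$ with $w_n(x')<q<w_0(x)-\eta$. Then $\tau_q(x)=n\delta$ and $\tau_q(x')=0$, so $\bar d_X(x,x')\ge\lambda n\delta$. ∎

**Lemma 4.4.** *Let $\delta>0$. For $u\in L^\infty(\mu)$, the set $\{w\in S_X:\delta|Dw|\le w-u\}$ has a least element $Ru$. The map $R$ is order preserving, $R0=0$, and $R(u+c)=Ru+c$.*

*For every probability density $\rho_0$ and every $n$, there is a countable family of chains $(\rho_0,\rho_1,\dots,\rho_n)$ of probability densities such that*
$$\Big|\int w(\rho_k-\rho_{k-1})\,d\mu\Big|\le\delta\int|Dw|\rho_k\,d\mu\qquad(w\in S_X,\ 1\le k\le n),\tag{4.1}$$
$$\int\rho_0\,R^nu\,d\mu=\sup_{\rm chains}\int\rho_nu\,d\mu\qquad(u\in L^\infty).\tag{4.2}$$

*Proof.* The set contains the constant $\|u\|_\infty$, is bounded below by $u$, and is stable under minima by locality. Take a decreasing sequence in it that minimizes $\int w\,d\mu$. By (2.1) the limit belongs to the set, and it is the least element. The stated properties of $R$, and its sublinearity, follow from the definition.

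Suppose $u_j\uparrow u$ boundedly, and let $w=\lim_j Ru_j$. By (2.1), $\delta|Dw|\le w-u$, so $w=Ru$. Applying this to $\inf_{i\ge j}u_i$ gives $Ru\le\liminf_j Ru_j$ whenever $u_j\to u$ boundedly.

For a probability density $\rho$, the sublinear functional $P_\rho(u)=\int\rho\,Ru\,d\mu$ therefore has sublevel sets closed under bounded convergence. Their intersections with closed balls of $L^\infty$ are convex and $L^2$-closed, hence weak\* closed. By the Krein–Šmulian theorem, $P_\rho$ is weak\* lower semicontinuous. By Hahn–Banach,
$$P_\rho(u)=\sup_{\rho'\in C(\rho)}\int\rho'u\,d\mu,\qquad C(\rho)=\Big\{\rho'\in L^1:\int\rho'v\,d\mu\le P_\rho(v)\ \text{ for all }v\in L^\infty\Big\}.$$

Testing with $v\le0$ and with $v=\pm1$ shows that each $\rho'\in C(\rho)$ is a probability density. For $v=\pm w-\delta|Dw|$ we have $Rv\le\pm w$. This gives (4.1) whenever $\rho_k\in C(\rho_{k-1})$. Iterating the last display gives (4.2) over all such chains. Countably many suffice because $L^1$ is separable. ∎

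*Proof of Theorem 4.1.* The implication (3)⇒(1) follows from Lemma 2.3. For (2)⇒(3), apply Lemma 3.1 to the family $\mathcal A$ of all $\alpha f\oplus\beta g$ with $f\in\mathcal A_X$, $g\in\mathcal A_Y$, $(\alpha,\beta)\in\mathbb Q^2$ and $N^*(\alpha,\beta)\le1$. For this family $d_{\mathcal A}=N(\bar d_X,\bar d_Y)$.

Assume (1). Fix $a,b,\eta>0$ and $n\ge1$, and put
$$c=N(a,b),\qquad\sigma=2c/n,\qquad\lambda=\eta/(\eta+\sigma).$$
Then $a|D_XF|+b|D_YF|\le c$. Take $R$ with $\delta=a/n$, and set $G^y=R^nF^y$. By (4.2) and Pettis' theorem, this defines $G\in L^\infty(\mu\otimes\nu)$.

*The variable $x$.* Since $\delta|DF^y|\le c/n$, we have $RF^y\le F^y+c/n$. Hence $w_k=R^kF^y$ satisfies $\delta|Dw_k|\le w_k-w_{k-1}\le c/n$. Lemma 4.3 gives
$$F^y\preceq_{\lambda a}G^y+\eta\quad\text{for a.e. }y.\tag{4.3}$$

*The variable $y$.* For a chain as in Lemma 4.4, put $h_k=\langle F,\rho_k\rangle\in S_Y$. By (4.1) and Lemma 2.2,
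$$|h_k-h_{k-1}|+\frac bn|Dh_k|\le\frac1n\big\langle a|D_XF|+b|D_YF|,\rho_k\big\rangle\le\frac cn.$$
Thus $w_k=kc/n-h_k$ satisfies $\frac bn|Dw_k|\le w_k-w_{k-1}\le\sigma$. Lemma 4.3 on $Y$ gives $h_n\preceq_{\lambda b}h_0+c+\eta$. Taking the supremum over the chains and using (4.2), we get
$$\langle G,\rho_0\rangle\preceq_{\lambda b}\langle F,\rho_0\rangle+c+\eta.$$
Let $\rho_0$ run over the normalized indicators of the cells of a refining, generating sequence of finite partitions of $X$. Martingale convergence for $L^2(\nu)$-valued maps yields
$$G_x\preceq_{\lambda b}F_x+c+\eta\quad\text{for a.e. }x.\tag{4.4}$$

*Conclusion.* Exchanging the factors gives a function $H$ with
$$F_x\preceq_{\lambda b}H_x+\eta,\qquad H^y\preceq_{\lambda a}F^y+c+\eta$$
for a.e. $x$ and $y$. By these relations, (4.3) and (4.4), Lemma 4.2 applies to
$$F_{00}=F,\quad F_{10}=G+\eta,\quad F_{01}=H+\eta,\quad F_{11}=F+c+2\eta.$$
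So, on a conull set, $F(x,y)-F(x',y')\le N(a,b)+2\eta$ whenever $\bar d_X(x,x')<\lambda a$ and $\bar d_Y(y,y')<\lambda b$. Intersect these sets over all rational $a,b,\eta>0$ and all $n$. Since $\lambda\to1$ as $n\to\infty$, we obtain (2). ∎

The properties (SL) and (Rad) make sense for the unit ball of any $\infty$-gradient.

**Corollary 4.5.** *Let $d_X,d_Y$ be extended pseudo-distances and $d=N(d_X,d_Y)$.*

(a) *If both factors satisfy* (SL), *so does the product.*

(b) *If $d_X,d_Y$ are Borel and both factors satisfy* (Rad), *so does the product.*

*Proof.* (a) In Theorem 4.1(3), use measurable 1-Lipschitz representatives of the functions $f$ and $g$. The approximants, truncated at $\pm\|F\|_\infty$, are then measurable and everywhere 1-Lipschitz for $d$. So is their upper limit, which represents $F$.

(b) *Step 1.* Let $A,B\subset X$ be Borel sets with $d_X\ge a>0$ on $A\times B$. We construct a Borel 1-Lipschitz function $f:X\to[0,a]$ with $f=a$ on $A$ and $f=0$ on $B$.

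Put $h=a\wedge d_X(\cdot,B)$. For Borel $g$ with $0\le g\le h$, the function $g^*(x)=\sup_{x'}(g(x')-d_X(x,x'))$ is 1-Lipschitz, and $g\le g^*\le h$. The sets $\{g^*>q\}$ and $\{h<q\}$ are analytic and disjoint. Lusin's separation theorem gives Borel sets $B_q$ with $\{g^*>q\}\subset B_q\subset\{h\ge q\}$. Then $g'=\sup_{q\in\mathbb Q,\,q>0}q1_{B_q}$ is Borel, and $g^*\le g'\le h$.

Start from $g_0=a1_A$ and set $g_{k+1}=g_k'$. The function $f=\lim g_k=\lim g_k^*$ is as required.

*Step 2.* Let $u,w$ be $\mu$-measurable. Suppose $u(x)\le w(x')$ for all $x,x'$ in a conull set with $d_X(x,x')<a$. We claim that $u\preceq_aw$.

We may assume that the conull set is Borel and that $u,w$ are Borel on it. For $q\in\mathbb Q$, apply Step 1 to its subsets $A=\{u>q\}$ and $B=\{w<q\}$. By (Rad), the resulting $f$ lies in $\mathbb L_X$. So $\bar d_X\ge a$ on $A\times B$ after a null set is removed from $X$. This proves the claim, and the same holds on $Y$.

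*Step 3.* Let $F$ be bounded, measurable and 1-Lipschitz for $d$. It is Borel on some conull Borel set $\Omega$. For $a,b>0$ put
$$G(x,y)=\sup\{F(x',y):(x',y)\in\Omega,\ d_X(x,x')<a\},$$
$$H(x,y)=\sup\{F(x,y'):(x,y')\in\Omega,\ d_Y(y,y')<b\},$$
with $\sup\emptyset=\inf F$. These functions and their sections are universally measurable, since their strict superlevel sets are analytic. By Step 2, Lemma 4.2 applies to
$$(F_{00},F_{10},F_{01},F_{11})=(F,\,G,\,H,\,F+N(a,b)).$$
Letting $a,b$ range over the positive rationals gives Theorem 4.1(2). Hence $F\in\mathbb L_{X\times Y}$. ∎

## 5. Proof of Theorem A

Here $N$ is the Euclidean norm. Recall that $f\in\mathcal F^\bullet_{\rm loc}$ if there are increasing quasi-open sets $G_n$, covering $X$ quasi-everywhere (q.e.), on each of which $f$ agrees with an element of $\mathcal F$. We write $\mathcal F_b=\mathcal F\cap L^\infty$ and $\mathcal E(u)=\mathcal E(u,u)$, and we use quasi-continuous versions. Energy measures are normalized by $\Gamma(u)(X)=\mathcal E(u)$; another normalization only rescales the forms.

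We use the following standard facts; see [MR, Chapters III–IV] and [Ku, §§3–5].

- $\mathcal F$ is separable, and convergent sequences in $\mathcal F$ have q.e. convergent subsequences. There is $e\in\mathcal F$ with $0<e\le1$ q.e. A countable subset of $\mathcal F_b$ separates points outside a polar set.
- Energy measures on $\mathcal F^\bullet_{\rm loc}$ charge no polar set. They satisfy the chain rule and the Cauchy–Schwarz inequality.
- For $G_n$ as above, the functions in $\mathcal F_b$ vanishing outside some $G_n$ are dense in $\mathcal F$.

Let $S$ be the set of bounded $f\in\mathcal F^\bullet_{\rm loc}$ with $\Gamma(f)\le Cm$ for some constant $C$. On $S$ put $|Df|=(d\Gamma(f)/dm)^{1/2}$. This does not require a carré du champ, and $S\cap\mathcal F$ need not be dense in $\mathcal F$.

**Lemma 5.1.** *This is an $\infty$-gradient, with unit ball $\mathbb L$, for any probability measure equivalent to $m$.*

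*Proof.* (G1) follows from the chain rule and Cauchy–Schwarz. For (G2) we make four observations.

(i) If $f$ is bounded and $fe\in\mathcal F$, then $f\in\mathcal F^\bullet_{\rm loc}$. Indeed, on $\{e>1/n\}$ it agrees with $fe/(e\vee n^{-1})\in\mathcal F$.

(ii) If $f\in S$ and $u\in\mathcal F$, then $fu\in\mathcal F$ and
$$\mathcal E(fu)\le2\|f\|_\infty^2\,\mathcal E(u)+2\int u^2|Df|^2\,dm.\tag{5.1}$$
For bounded $u$ vanishing outside one of the sets $G_n$ associated with $f$, this follows from the Leibniz rule. The general case follows by density and closedness.

(iii) If $f\in\mathcal F^\bullet_{\rm loc}$ is bounded and $u,fu,f^2u\in\mathcal F_b$, the Leibniz rule gives
$$Q_f(u):=\mathcal E(fu)-\mathcal E(f^2u,u)=\int u^2\,d\Gamma(f).\tag{5.2}$$

(iv) Let $g\in L^\infty_+$. If $\int u^2\,d\Gamma(f)\le\int u^2g^2\,dm$ for all $u\in\mathcal F_b$, then $\Gamma(f)\le g^2m$. To see this, take $u=ev$ with $v$ in the algebra $\mathcal F_b+\mathbb R$. This algebra generates the Borel $\sigma$-algebra outside a polar set. It is therefore dense in $L^2$ of the finite measure $e^2(\Gamma(f)+m)$, and the inequality extends to indicators $v$.

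Together these show that, for $f\in L^\infty$ and $g\in L^\infty_+$,
$$f\in S,\ |Df|\le g\iff f\mathcal F_b\subset\mathcal F\ \text{ and }\ Q_f(u)\le\int u^2g^2\,dm\ \text{ for all }u\in\mathcal F_b.\tag{5.3}$$

Now let $f_n\to f$ as in (G2), and let $u\in\mathcal F_b$. By (5.1), $f_nu$ and $f_n^2u$ are bounded in $\mathcal F$. So they converge weakly in $\mathcal F$ to $fu$ and $f^2u$. Thus $Q_f(u)\le\liminf Q_{f_n}(u)$, and (5.3) gives (G2). ∎

The product form is
$$\mathcal E(U)=\int\mathcal E_X(U^y)\,dm_Y(y)+\int\mathcal E_Y(U_x)\,dm_X(x),$$
defined on all $U\in L^2$ for which it is finite. It is again a Dirichlet space; see [BH, Chapter V] and [DS2, Proposition 5.3].

**Lemma 5.2.** *The set $\mathbb L$ of the product form equals the unit ball $\mathbb L_{X\times Y}$ of Section 4.*

*Proof.* Let $F\in\mathbb L_{X\times Y}$ and $U\in\mathcal F_b$. Applying (5.1) and (5.2) to sections gives $FU\in\mathcal F$ and $Q_F(U)=\int U^2|\nabla F|^2\le\|U\|_2^2$. By (5.3), $F\in\mathbb L$.

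Conversely, let $F\in\mathbb L$. Then $F\cdot(e_X\otimes e_Y)\in\mathcal F$. By (i), almost all sections of $F$ lie in the broad local domains. Test (5.3) with $u\otimes v$, where $u\in\mathcal F_{X,b}$ and $v\in\mathcal F_{Y,b}$. By (5.2) on sections,
$$\int v(y)^2\Big(\int u^2\,d\Gamma(F^y)\Big)dm_Y(y)+\int u(x)^2\Big(\int v^2\,d\Gamma(F_x)\Big)dm_X(x)\le\|u\|_2^2\|v\|_2^2.\tag{5.4}$$

Drop the second term. The functions $v$ are dense in $L^2(m_Y)$, so Fatou's lemma gives $\int u^2\,d\Gamma(F^y)\le\|u\|_2^2$ for a.e. $y$. Outside a single null set, this holds for a countable $\mathcal F_X$-dense set of functions $u$. By q.e. convergence and Fatou's lemma it then holds for all $u$. By (iv), $F^y\in\mathbb L_X$ for a.e. $y$.

Symmetrically, $F_x\in\mathbb L_Y$ for a.e. $x$, so $F\in J$. Now (5.4) reads $\int(u\otimes v)^2|\nabla F|^2\le\|u\|_2^2\|v\|_2^2$. This extends to all $u,v\in L^2$, in particular to indicators. Hence $|\nabla F|\le1$. ∎

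**Parts (a) and (b).** The "if" statements follow from Lemmas 5.1 and 5.2 and Corollary 4.5.

By Lemma 5.2, $f\otimes1\in\mathbb L$ if and only if $f\in\mathbb L_X$. Also, $f\otimes1$ is 1-Lipschitz, or continuous, exactly when $f$ is. Finally, almost every section of a 1-Lipschitz representative of $f\otimes1$ is a 1-Lipschitz representative of $f$. These remarks prove "only if" in (a), (b) and (c).

**Part (c).** Since the distances are continuous, Lipschitz functions are continuous. Suppose both factors satisfy (cSL). Let $S_X^c$ consist of the elements of $S_X$ with a continuous representative. It satisfies (G1).

It also satisfies (G2). By (cSL), the continuous representatives of the $f_n$ are equi-Lipschitz, so their upper limit is a continuous representative of $f$.

Thus $S_X^c$ and $S_Y^c$ are $\infty$-gradients satisfying (SL). By Lemma 5.2, a continuous $F\in\mathbb L$ lies in the unit ball of their product. By Corollary 4.5(a), it has a 1-Lipschitz representative. This representative is continuous, so it equals $F$ by full support.

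**Part (d).** Each factor satisfies (cSL) for its intrinsic distance. By (c), the intrinsic distance of the product is at most $d$. For the reverse inequality, test with $\alpha f\oplus\beta g$, where $f\in\mathbb L_X$ and $g\in\mathbb L_Y$ are continuous and $\alpha^2+\beta^2\le1$.

**Part (e).** The product form is now the sum over $i$ of the integrated energies in the $i$-th variable, defined wherever this sum is finite [BH, Chapter V]. We define its set $\mathbb L$ by the right-hand side of (5.3) with $g=1$. This needs no topology, and it agrees with the earlier definition whenever the form is quasi-regular.

Repeat the proof of Lemma 5.2 with $X=X_i$, with $Y$ the product of the other factors, and with $v$ in the algebraic tensor product of their spaces $\mathcal F_b$. It shows that $\mathbb L$ consists of the bounded $F$ whose sections in each variable are a.e. in $S_{X_i}$ and satisfy $\sum_i|D_{X_i}F|^2\le1$. The same description holds for finite products. Summing (5.1) over the variables, the last paragraph of the proof of Lemma 5.1 shows that $\mathbb L$ is closed under bounded convergence.

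For bounded measurable $F$, let $F_n$ be its integral over the variables of index greater than $n$. Then $F_n\to F$ boundedly. Parts (a) and (b) hold for finite products by induction.

Suppose the factors satisfy (SL) and $F\in\mathbb L$. By Lemma 2.2(b) and Jensen's inequality, $F_n$ lies in the unit ball of the $n$-fold product. So the $F_n$ have uniformly bounded measurable 1-Lipschitz representatives. Their upper limit is one for $F$.

Suppose the factors satisfy (Rad), with Borel distances, and $F$ is 1-Lipschitz. Then each $F_n$ is 1-Lipschitz, so $F_n\in\mathbb L$, and hence $F\in\mathbb L$. The converses are proved as before. ∎

## 6. Density of tensor products

**Theorem 6.1.** *Let $X,Y$ carry $p$-gradients with $p<\infty$, and let $F\in J$. There are $F_n$ in the algebraic tensor product $S_X\otimes S_Y$ such that $F_n\to F$ boundedly and*
$$|D_XF_n|\to|D_XF|,\qquad|D_YF_n|\to|D_YF|\qquad\text{in }L^p.$$

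*Proof.* **Step 1: an energy.** Let $M=\|F\|_\infty$. By de la Vallée Poussin's lemma there is an increasing, strictly convex $\psi:[0,\infty)\to[0,\infty)$ with
$$\psi(0)=0,\qquad\lim_{t\to\infty}\psi(t)/t^p=\infty,\qquad\psi(|\nabla F|)\in L^1.$$
For $u\in L^2(\mu)$, put $E(u)=\int\psi(|Du|)\,d\mu$ if $u\in S_X$ has essential oscillation at most $2M$. Put $E(u)=\infty$ otherwise.

This functional satisfies the hypotheses of Lemma 3.2. Convexity and invariance under constants are clear. The oscillation bound is stable under $\wedge$ and $\vee$, so the lattice inequality follows from locality.

For lower semicontinuity, let $u_n\to u$ in $L^2$ with $E(u_n)$ converging to a finite limit. The $u_n$ are uniformly bounded, and $u$ inherits the oscillation bound. A subsequence of $|Du_n|$ converges weakly in $L^p$ to some $h$, by Dunford–Pettis if $p=1$. Since the sets $K_{M'}$ are weakly closed, $u\in S_X$ and $|Du|\le h$. Thus $E(u)\le\int\psi(h)\,d\mu\le\lim E(u_n)$.

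Fix $\varepsilon\in(0,1)$, and let $T$ be the map of Lemma 3.2 for $\varepsilon E$. It takes values in $S_X$.

**Step 2: a smooth finite-dimensional version of $T$.** Take a partition $A_1,\dots,A_k$ of $X$ into sets of positive measure, and identify $z\in\mathbb R^k$ with $\sum_iz_i1_{A_i}$. Let $v_i(y)$ be the mean of $F^y$ over $A_i$. Choose the partition so fine that
$$\int\|F^y-v(y)\|_2^2\,d\nu(y)\le\varepsilon^2.\tag{6.1}$$

Let $\xi$ be a random vector with a smooth even density supported in $[-1,1]^k$. Let $U$ be independent of $\xi$ and uniform on $[0,1]$. With $\mathbf 1=(1,\dots,1)$ and coordinatewise integer parts, put
$$Z_z=\varepsilon\lfloor z/\varepsilon+\xi+U\mathbf 1\rfloor,\qquad\Phi(z)=\mathbb E\,[TZ_z]=\sum_{q\in\varepsilon\mathbb Z^k}\pi_q(z)\,Tq,$$
where $\pi_q(z)=\mathbb P(Z_z=q)$. The functions $\pi_q$ are smooth, the sum is locally finite, and $\|Z_z-z\|_\infty\le2\varepsilon$. The map $\Phi$ has three properties.

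- It is order preserving, because $z\mapsto Z_z$ and $T$ are.
- It satisfies $\Phi(z+c\mathbf 1)=\Phi(z)+c$. Indeed, $\gamma(s)=T(\varepsilon\lfloor z/\varepsilon+\xi+s\mathbf 1\rfloor)$ obeys $\gamma(s+1)=\gamma(s)+\varepsilon$. Hence $\int_{c/\varepsilon}^{c/\varepsilon+1}\gamma=\int_0^1\gamma+c$.
- It satisfies $\int\Phi(z)\,d\mu=\sum_i\mu(A_i)z_i$. Indeed, $T$ preserves integrals, and $\mathbb EZ_z=z$ because $\int_0^1\lfloor t+s\rfloor\,ds=t$.

Differentiating these three properties gives
$$\partial_i\Phi(z)\ge0,\qquad\sum_i\partial_i\Phi(z)=1,\qquad\int\partial_i\Phi(z)\,d\mu=\mu(A_i).\tag{6.2}$$
Fix Borel representatives of the $Tq$. By continuity in $z$, the first two relations hold for all $z$ at every $x$ outside a single null set. Define
$$F_\varepsilon(x,y)=\Phi(v(y))(x)=\sum_q(Tq)(x)\,\pi_q(v(y)).$$
The sum is finite because $v$ is bounded, and $v_i\in S_Y$ by Lemma 2.2. Thus $F_\varepsilon\in S_X\otimes S_Y$. Also $|F_\varepsilon|\le M+2\varepsilon$.

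**Step 3: the variable $y$.** By (G1) and (6.2),
$$|D_YF_\varepsilon|(x,y)\le\sum_i\partial_i\Phi(v(y))(x)\,|Dv_i|(y),$$
and the right-hand side is a convex combination. Jensen's inequality, (6.2) and Lemma 2.2(b) give, for a.e. $y$,
$$\int\psi(|D_YF_\varepsilon|)\,d\mu\le\sum_i\mu(A_i)\,\psi(|Dv_i|(y))\le\int\psi(|D_YF|)\,d\mu.\tag{6.3}$$

**Step 4: the variable $x$.** By minimality of $Tq$,
$$\varepsilon E(Tq)+\|Tq-q\|_2^2\le\varepsilon E(F^y)+\|F^y-q\|_2^2.$$
Put $q=Z_{v(y)}$, take expectations and integrate in $y$. By (6.1), the last term contributes at most $9\varepsilon^2$. Write $I=\iint\psi(|D_XF|)$. By convexity,
$$\iint\psi(|D_XF_\varepsilon|)\le I+9\varepsilon,\qquad\|F_\varepsilon-F\|_2\le(\varepsilon I+9\varepsilon^2)^{1/2}+3\varepsilon.\tag{6.4}$$

**Step 5: convergence.** Choose $\varepsilon_n\to0$ so that $F_n=F_{\varepsilon_n}\to F$ boundedly. Let $g_n$ and $g$ be the partial gradients of $F_n$ and $F$ in one of the two variables. By (6.3) or (6.4),
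$$\limsup_n\iint\psi(g_n)\le\iint\psi(g).$$
In particular, the functions $g_n^p$ are uniformly integrable.

Let $h$ be a weak $L^p$-limit of a subsequence of $g_n$. By Mazur's lemma, convex combinations of its tails converge to $h$ in $L^p$. Passing to a dominated a.e. convergent subsequence and applying (2.1) on sections gives $g\le h$. On the other hand, $\iint\psi(h)\le\iint\psi(g)$. So $h=g$, and $g_n\rightharpoonup g$.

By weak lower semicontinuity, the integrals of the nonnegative functions
$$\tfrac12\psi(g_n)+\tfrac12\psi(g)-\psi\big(\tfrac12(g_n+g)\big)$$
tend to $0$. Strict convexity gives $g_n\to g$ in measure. Uniform integrability then gives convergence in $L^p$. ∎

## 7. Proof of Theorem B

Write $Z=X\times Y$. We may assume that the measures have full support, since $p$-almost every nonconstant curve lies in the support. Besides the basic calculus of upper gradients, we use two known results. Both hold for $1\le p<\infty$.

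- *Closure* [HKST, Proposition 7.3.7]. If $f_n\in W^{1,p}$, $|Df_n|\le g_n$, and $f_n\to f$, $g_n\to g$ in $L^p$, then $f\in W^{1,p}$ and $|Df|\le g$.
- *Density in energy* ([EB, Theorem 1.1]; [AGS1] for $p>1$). For $f\in W^{1,p}$ there are Lipschitz functions $f_n$ with $f_n\to f$ and $\operatorname{lip}_af_n\to|Df|$ in $L^p$. Here $\operatorname{lip}_af(x)=\inf_{r>0}\operatorname{Lip}(f|_{B(x,r)})$.

### Probability measures and bounded functions

On each of $X$, $Y$ and $Z$, the space $S=W^{1,p}\cap L^\infty$ with $|D\cdot|$ is a $p$-gradient. Indeed, (G1) is the chain rule along $p$-almost every curve, and (G2) follows from closure. We show that $S_Z=J$ and $|DF|=|\nabla F|$.

An absolutely continuous curve $(\alpha,\beta)$ in $Z$ has speed $N(|\dot\alpha|,|\dot\beta|)$. So if $h_1,h_2$ are upper gradients of $f\in S_X$ and $g\in S_Y$, then $N^*(h_1,h_2)$ is an upper gradient of $f\oplus g$. Letting $h_1\to|Df|$ and $h_2\to|Dg|$ in $L^p$, we get
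$$f\oplus g\in S_Z,\qquad|D(f\oplus g)|\le|\nabla(f\oplus g)|.\tag{7.1}$$

Next let $F=\sum_{i=1}^kf_i\otimes g_i\in S_X\otimes S_Y$. It lies in $S_Z$ by (7.1) and (G1). For $s,t\in\mathbb Q^k$,
$$F=(t\cdot f\oplus s\cdot g)-s\cdot t+\sum_i(f_i-s_i)\otimes(g_i-t_i).$$
Apply (7.1) to the first term, and (G1) for both gradients to the last. This gives, a.e.,
$$|DF|\le|\nabla F|+2\sum_i\big(|g_i-t_i|\,|Df_i|+|f_i-s_i|\,|Dg_i|\big).$$
Taking the pointwise infimum over $s,t$ yields $|DF|\le|\nabla F|$. By Theorem 6.1 and closure, **every** $F\in J$ lies in $S_Z$ and satisfies $|DF|\le|\nabla F|$.

For the converse, note that on each factor $S^\infty=\{f\in S:|Df|\in L^\infty\}$ is an $\infty$-gradient satisfying (Rad). By Corollary 4.5(b), every bounded $L$-Lipschitz function $F$ on $Z$ lies in $J$ and has $|\nabla F|\le L$.

Apply this to bounded McShane extensions of the restrictions of $F$ to the sets of a countable base. By locality, $|\nabla F|\le\operatorname{lip}_aF$ a.e. For general $F\in S_Z$, truncate the approximations given by density in energy at $\pm\|F\|_\infty$. The sets $K_M$ of the $p$-gradient $(J,|\nabla\cdot|)$ are closed, so $F\in J$ and $|\nabla F|\le|DF|$.

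### The general case

Choose probability measures $\mu=\omega_Xm_X$ and $\nu=\omega_Ym_Y$ whose densities are bounded, and bounded away from zero on bounded sets. Every curve is bounded, so this change of measure does not alter the families of $p$-modulus zero in $X$, $Y$ or $Z$. Let $S$ and $J$ refer to the new measures.

Write $f^{(k)}=(-k)\vee f\wedge k$. On each of the three spaces, closure gives the following for $f,g\in L^p(m)$:
$$f\in W^{1,p}(m),\ |Df|\le g\iff f^{(k)}\in S,\ |Df^{(k)}|\le g\ \text{ for all }k.$$
In that case $|Df^{(k)}|=1_{\{|f|<k\}}|Df|$. Applying this to $F$ and to its sections reduces **(a)** to the case just proved.

For **(b)**, we may assume that $F$ is bounded with bounded support, since such functions are norm dense. Take $F_n$ from Theorem 6.1. By (1.1), $|DF_n|\to|DF|$ in $L^p$ on bounded sets.

Let $\chi=\chi_X\otimes\chi_Y$ be a Lipschitz cutoff with bounded support, equal to $1$ on a neighbourhood $O$ of the support of $F$. On $O$ we have $|D(\chi F_n)|=|DF_n|$. Outside $O$,
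$$|D(\chi F_n)|\le\chi|DF_n|+|F_n|\,|D\chi|\to0\quad\text{in }L^p.$$
So $\chi F_n$ is the required sequence.

For **(c)**, let $f\in S_X$ with $f\ge0$ and $|Df|\le1$, and fix $o\in X$. The functions $f\wedge(k-d_X(\cdot,o))^+$ lie in $W^{1,p}(m_X)$, have gradient at most $1$, and converge boundedly to $f$. Hence $f$ has a 1-Lipschitz representative. Adding constants, we see that $S_X^\infty$ satisfies (SL), and likewise $S_Y^\infty$.

Now let $F\in W^{1,p}(Z)$ with $|DF|\le1$. By (a) and Corollary 4.5(a), each truncation of $F$ has a 1-Lipschitz representative. So $F$ is 1-Lipschitz on a conull set, and McShane's extension theorem finishes the proof. ∎
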